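\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}

\title{Kernel functions and joint eigenbases for the quantum dimer integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

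\begin{document}
\maketitle

\begin{abstract}
Goncharov and Kenyon attached a quantum integrable system to every convex lattice polygon. Its Hamiltonians are analytic difference operators that commute algebraically. We prove that their Friedrichs extensions, together with those of the modular dual Hamiltonians, have a common orthonormal basis of eigenvectors and a discrete joint spectrum. This holds for every polygon, every positive Planck constant and all positive values of the Casimirs. Each joint eigenvalue yields a square-integrable solution of the quantized spectral curve and its modular dual. The proofs rest on a new kernel function, with one hyperbolic gamma function for each edge of the dimer graph.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper establishes the existence of joint eigenbases for the quantum dimer (or cluster) integrable systems of Goncharov and Kenyon~\cite{GK13}. A convex lattice polygon with $g$ interior points gives rise to such a system, with $g$ Hamiltonians acting in $L^2(\R^g)$. The periodic relativistic Toda chains and the XXZ chains of any rank arise from special polygons.

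The commutativity proved in \cite{GK13} is an identity in a quantum torus. For unbounded operators such an identity does not imply that self-adjoint extensions have commuting spectral projections, or that a single joint eigenvector exists. A discrete joint spectrum is nevertheless the premise of the exact quantization conditions conjectured for all polygons by Franco, Hatsuda and Mari\~no~\cite{FHM16}. Their conditions are also invariant under $\hbar\to4\pi^2/\hbar$, which suggests that the eigenvectors are shared by the modular dual Hamiltonians.

The earlier results known to us concern special polygons. For $g=1$ there is only one Hamiltonian, and discreteness of its spectrum was proved for many such operators in \cite{KM16,LST16}. For chains with $2\times2$ Lax matrices, kernel functions, Baxter operators and separation of variables are available \cite{KLS02,BT06,HR12,BKP18,DKM19}, and the open Toda chain was diagonalized in~\cite{SS18}. We treat all polygons at once, without using a Lax matrix.

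The idea comes from the work of Halln\"as and Ruijsenaars on the relativistic conical function~\cite{HR18}. They start from a product of hyperbolic gamma functions and reduce its kernel identities to an elementary hyperbolic identity. A contour shift then gives a family of integral operators commuting with a Hamiltonian and its modular dual. In \cite{HR18} the eigenfunctions are known, and they diagonalize the integral operators. Here the integral operators are compact, and they produce the eigenfunctions. Using kernel functions in this direction was proposed by Ruijsenaars for elliptic Calogero-Moser systems~\cite{R09}.

We now describe the systems. Fix $a_+,a_->0$ and put
\be
a\equiv(a_++a_-)/2,\qquad \ga\equiv\pi/a_+a_-,\qquad \hbar\equiv2\pi a_+/a_-.
\ee
Consider a finite bipartite graph on the oriented torus, without univalent vertices and with discs as faces. Its sets of vertices, edges and faces are $V,E,F$, so that $|E|=|V|+|F|$. We write $e=bw$ for an edge with black end $b$ and white end $w$. A zigzag path turns maximally right at black vertices and maximally left at white ones. As in \cite{GK13}, the graph is assumed to be \emph{minimal}: in the universal cover no zigzag path is closed or uses an edge twice, and no two of them pass through two common edges in the same order.

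Choose a lift of each vertex. The lift of $e=bw$ that starts at the chosen lift of $b$ ends at the translate by some $k_e\in\Z^2$ of the chosen lift of $w$. For $m\in\R^E$ we put $[m]\equiv\sum_em_ek_e$. We identify a (perfect) matching $M$ with its indicator function. The Newton polygon is the convex hull of the points $[M]$. We need three standard facts on minimal graphs, for which see \cite[Section~3]{GK13}, \cite[Section~3]{Gul08} and \cite{IU11,IU15}.
\begin{itemize}
\item[(G1)] The polygon is two-dimensional, and each of its corners equals $[M]$ for exactly one matching $M$, called a corner matching.
\item[(G2)] The cycles forming the symmetric difference of the matchings at two adjacent corners are zigzag paths.
\item[(G3)] Every edge belongs to a corner matching.
\end{itemize}
Let $\cR$ be the set of convex combinations of the corner matchings in which all coefficients are positive. By (G3), any $\rho\in\cR$ satisfies $0<\rho_e<1$ for all $e$.

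Next, number the edges $e_1,\ldots,e_d$ at each vertex $v$ counterclockwise, and set
\be
\sigma_v(e_i;m)\equiv\frac12\Big(\sum_{j>i}m_{e_j}-\sum_{j<i}m_{e_j}\Big).
\ee
This gives two skew forms on $\R^E$, which we extend bilinearly to $\C^E$:
\begin{align}
\om(m,m')&\equiv\sum_{e=bw}m_e\big(\sigma_b(e;m')-\sigma_w(e;m')\big),\\
\iota(m,m')&\equiv\sum_{e=bw}m_e\big(\sigma_b(e;m')+\sigma_w(e;m')\big).
\end{align}
On the cycle space
\be
\cZ\equiv\Big\{m\in\R^E\ \Big|\ \sum_{e\ni v}m_e=0\ \text{for all}\ v\in V\Big\}
\ee
they do not depend on the choice of first edges. There $\iota$ is the intersection form of the torus, also written $\iota([m],[m'])$, and $\om$ is the form of~\cite{GK13}. The latter is integer-valued on integer cycles, has rank $2g$, and its kernel $\ker\om\subset\cZ$ contains the zigzag paths. By (G2), differences of corner matchings lie in $\ker\om$.

The Hilbert space $\cH=L^2(\R^g)$ carries the irreducible unitary representations of the Weyl relations
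\be\label{Weyl}
W(m)W(m')=e^{i\ga\om(m,m')}W(m+m'),\qquad m,m'\in\cZ.
\ee
Up to equivalence these are given by
\be\label{Wc}
W(m)=e^{ic(m)}W_0(m),
\ee
where $W_0$ is the Schr\"odinger representation of $\cZ/\ker\om$, and the real linear form $c$ on $\cZ$ fixes the Casimirs. For $\mu\in\cZ$, we write $W(-i\mu)$ for the positive self-adjoint operator with $W(-i\mu)^{is}=W(s\mu)$. On the span $\cD$ of the Gaussian functions, $W(m)$ is defined for all complex $m$, see Appendix~C.

Fixing a corner matching $M_*$, the Hamiltonians and their modular duals are
\be\label{Ham}
H_{\de,k}\equiv\sum_{[M]=k}W(-ia_\de(M-M_*)),\qquad\de=+,-,
\ee
where $k$ runs over the classes of matchings. We also use the sum
\be
H\equiv\sum_kH_{+,k}.
\ee
These operators are positive on $\cD$ and leave $\cD$ invariant. The same symbols denote their Friedrichs extensions. Replacing $M_*$ by $\rho\in\cR$ multiplies $H_{\de,k}$ by a positive number independent of $k$, and we make this replacement whenever $\rho$ is fixed. We have
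\be\label{alg}
H_{\de,k}H_{\de',k'}\,\xi=H_{\de',k'}H_{\de,k}\,\xi,\qquad\xi\in\cD.
\ee
For $\de=\de'$ this is the commutativity theorem of \cite[Section~3]{GK13}. For $\de\ne\de'$ it holds term by term, by \eqref{Weyl} and integrality of $\om$.

Our results, and the plan of the paper, are as follows. Section~2 is devoted to the kernel function
\be\label{K}
\cK(\rho;m)\equiv\prod_{e\in E}G(m_e-ia+2ia\rho_e),\qquad\rho\in\cR,\quad m\in\cZ,
\ee
where $G$ is the hyperbolic gamma function of Appendix~A, and to the operators
\be\label{Q}
Q(\rho;h)\equiv\int_{m\in\cZ,\ [m]=h}\cK(\rho;m)W(m)\,dm,\qquad h\in\R^2.
\ee
The kernel identities reduce to an identity for sums over matchings (Proposition~\ref{Pid}), which we prove by computing one determinant in two ways. It follows that $Q(\rho;h)$ is a compact operator commuting with all Hamiltonians (Theorem~\ref{Tcom}).

Such operators give no information on their common null space. In Section~3 we show that for $c=0$ a multiple of $Q(\rho;0)$ converges to the identity when $\rho$ approaches a side of the polygon (Theorem~\ref{Tlim}). In Section~4 we combine this with analyticity in $c$ to obtain the main result, Theorem~\ref{Tmain}: \emph{for every minimal graph and all $a_+,a_-,c$, the operators $H_{\de,k}$ have an orthonormal basis of joint eigenvectors and a discrete joint spectrum.} In Section~5 we show that every joint eigenvalue gives an $L^2$ solution of two dual Baxter equations (Theorem~\ref{TBax}). We do not prove the explicit quantization conditions of \cite{FHM16}, nor that the joint spectrum is simple. The estimates behind the contour shifts and the limit are collected in Appendix~B.

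Several ingredients have appeared in other contexts. The vectors $2\rho$ are the trial R-charges of \cite{BZ05,Gul08}. Products like \eqref{K} occur as integrands of partition functions in \cite{BMS07,Yam12}. The edge weights in the proof of Proposition~\ref{Pid} are the Coulomb gauges of \cite{KLRR22}, and their relation to piecewise affine functions goes back to~\cite{KS04}. Degenerating a Baxter operator by pinching its contour is a familiar device, see for instance~\cite{RR25}.

\section{Kernel identities for $\cK(\rho;m)$}

We start with three combinatorial remarks. First, for $e=bw$ let $f(e)$ and $f'(e)$ be the faces before and after $e$ in the counterclockwise order around $b$. For $y\in\R^F$ put $(\partial y)_e\equiv y_{f'(e)}-y_{f(e)}$. These cycles form the space
\be
\cB\equiv\{m\in\cZ\mid[m]=0\}.
\ee
The sums $\sigma_b(e;\partial y)$ and $-\sigma_w(e;\partial y)$ telescope. Both equal $-(y_{f(e)}+y_{f'(e)})/2$ plus a term depending only on the vertex. Therefore
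\be\label{omex}
\om(\mu,\partial y)=-\sum_e\mu_e\,(y_{f(e)}+y_{f'(e)}),\qquad\mu\in\cZ.
\ee

Second, let the face $f$ have $2l_f$ sides, counted with multiplicity. Then every convex combination $\rho$ of corner matchings satisfies
\be\label{face}
\sum_{e\ \text{side of}\ f}\rho_e=l_f-1.
\ee
It suffices to check this for a corner matching. Both sides sum to $|V|$ over all faces, which settles the case $|F|=1$. If $|F|>1$, the matching cannot contain every other side of $f$, since switching it around $f$ would contradict (G1). So the left-hand side is at most $l_f-1$ for every face, and equality follows.

Third, give the edge $e=bw$ the phase $\exp(-2\pi i\sigma_b(e;\rho))$. For cyclically consecutive edges $e,e'$ at $b$ we have $2\sigma_b(e;\rho)-2\sigma_b(e';\rho)=\rho_e+\rho_{e'}$ modulo $2$. By \eqref{face}, the alternating product of the phases around $f$ is $(-1)^{l_f-1}$. Thus they differ from a system of Kasteleyn signs by a flat connection. Kasteleyn's theorem on the torus states that the product of the Kasteleyn signs over $M$, times the sign $\sgn(M)$ of $M$ as a permutation, depends only on $[M]$, see \cite[Section~3.1]{KOS06}. Hence
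\be\label{phase}
\vartheta_k\equiv\sgn(M)\exp\big(-i\pi(\om+\iota)(M,\rho)\big),\qquad[M]=k,
\ee
depends only on $k$ and $\rho$.

For $\rho\in\cR$ and $t\in\cZ$ we now introduce
\be
S_k^\pm(t)\equiv\sum_{[M]=k}e^{\pm\om(M-\rho,t)}\prod_{e\in M}\sinh(t_e+i\pi\rho_e),\qquad\hat k\equiv k-[\rho].
\ee

\begin{proposition}\label{Pid}
For all $k$ and $t\in\cZ$ we have
\be\label{id1}
S_k^+(t)=S_k^-(t).
\ee
Moreover,
\be\label{id2}
\sum_k\vartheta_k\,e^{-\iota(\hat k,[t])}S_k^-(t)=0.
\ee
\end{proposition}

\begin{proof}
Put $\theta\equiv t+i\pi\rho$. Its entries sum to $i\pi$ at each vertex. Hence there is a unique function $z$ on the faces of the universal cover that equals $1$ on a base face and satisfies
\[
z_{f'(e)}=e^{2\theta_e}z_{f(e)}.
\]
Translations multiply $z$ by a character $\lambda$ of $\Z^2$. We call $Ce^{l(t)}$ an elementary factor if $C\ne0$ is constant and $l$ is linear. All values of $z$ and $\lambda$ are elementary factors. We write $\doteq$ for equality up to an elementary factor that depends neither on $k$ nor on the character $\chi$ introduced next.

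For a character $\chi:\Z^2\to\C^*$, consider the functions on the universal cover that are multiplied by $\chi$ under translations. Let $\mathsf F_\chi$, $\mathsf W_\chi$, $\mathsf B_\chi$ and $\mathsf A_\chi$ be the spaces of such functions on faces, on white vertices, on black vertices, and on angles $(w,f)$ of faces at white vertices. Orbit representatives provide bases. Define
\be\label{seq}
0\to\mathsf F_\chi\oplus\mathsf W_\chi\xrightarrow{\ A\ }\mathsf A_\chi\xrightarrow{\ D\ }\mathsf B_\chi\to0
\ee
by
\[
A(Y,\alpha)_{(w,f)}\equiv Y_f-\alpha_w,\qquad(Dp)_b\equiv\sum_{e=bw}\big(p_{(w,f'(e))}-p_{(w,f(e))}\big).
\]
Clearly $DA=0$.

We claim that \eqref{seq} is exact for $\chi\ne1$. If $A(Y,\alpha)=0$, then $Y$ is constant, so $Y$ and $\alpha$ vanish. If $Dp=0$, the differences of $p$ across the edges sum to zero around every vertex of either colour. They are therefore the differences of a function $Y$ on the faces of the plane. Since $H^1(\Z^2,\chi)=0$, we can add a constant to get $Y\in\mathsf F_\chi$. Then $Y-p$ is constant around each white vertex, so $p$ lies in the image of $A$. Finally, $D$ is onto because $\dim\mathsf A_\chi=|E|=|V|+|F|$.

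It follows that for every linear map $J:\C^{|V|/2}\to\mathsf A_\chi$ we have
\be\label{tors}
\det(A\,|\,J)=\tau(\chi)\det(DJ),
\ee
where $\tau$ is a rational function that does not depend on $J$. It is finite and nonzero on $(\C^*)^2$ with one point removed, so it is a constant times a monomial.

We apply this to the map $J:\mathsf W_{\chi/\lambda}\to\mathsf A_\chi$ given by $(J\beta)_{(w,f)}\equiv\beta_wz_f$. The maps $L(z,\chi)\equiv(A\,|\,J)$ and $K(z,\chi)\equiv DJ$ then read
\[
L(Y,\alpha,\beta)_{(w,f)}=Y_f-\alpha_w+\beta_wz_f,\qquad(K\beta)_b=\sum_{e=bw}(z_{f'(e)}-z_{f(e)})\beta_w.
\]
The first one has the symmetry
\[
z^{-1}L(z,\chi)(Y,\alpha,\beta)=L(1/z,\chi/\lambda)(Y/z,-\beta,-\alpha).
\]
Since $\tau$ is a monomial, \eqref{tors} gives
\be\label{KK}
\det K(z,\chi)\doteq\det K(1/z,\chi/\lambda).
\ee

Next we expand both sides. If $z_b$ is the value of $z$ just before the first edge at $b$, then
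\[
z_{f'(e)}^{\pm1}-z_{f(e)}^{\pm1}=\mp2z_b^{\pm1}e^{\mp2\sigma_b(e;\theta)}\sinh\theta_e.
\]
For $[M]=k$, the sum of $2\sigma_b(e;\theta)$ over $e\in M$ equals
\[
(\om+\iota)(M,\theta)=\om(M-\rho,t)+\iota(\hat k,[t])+(\om+\iota)(\rho,t)+i\pi(\om+\iota)(M,\rho).
\]
Using \eqref{phase}, we obtain
\begin{align}
\det K(z,\chi)&\doteq\sum_k\chi(k)\lambda(k)^{-1}\vartheta_k\,e^{-\iota(\hat k,[t])}S_k^-(t),\label{det1}\\
\det K(1/z,\chi/\lambda)&\doteq\sum_k\chi(k)\vartheta_k^{-1}e^{\iota(\hat k,[t])}S_k^+(t).
\end{align}
Comparing coefficients in \eqref{KK} yields
\[
S_k^+(t)=C_ke^{l_k(t)}S_k^-(t),
\]
where $C_k$ is constant and $l_k(t)$ is linear in $t$ and affine in $k$.

It remains to determine these factors. Since $0<\rho_e<1$, we have $S_k^+(0)=S_k^-(0)\ne0$, so $C_k=1$. If $k$ is a corner, its only matching satisfies $M-\rho\in\ker\om$, so $l_k=0$. An affine function that vanishes at all corners is zero. This proves \eqref{id1}.

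Finally, $K(z,\lambda)$ annihilates the constant function $\beta=1$. Hence \eqref{id2} follows from \eqref{det1} with $\chi=\lambda$.
\end{proof}

As an illustration, take the hexagonal graph with three faces and $\rho_e=1/3$. Its nontrivial Hamiltonian is a multiple of $e^x+e^p+e^{-x-p}$ with $[x,p]=i\hbar$. For $t\in\cB$, the identity \eqref{id1} becomes
\[
\sin^3A\,\sin(B-C)+\sin^3B\,\sin(C-A)+\sin^3C\,\sin(A-B)=0,\quad A+B+C=\pi.
\]

To connect the proposition with \eqref{K}, note that $2a\rho+a_\de(M-\rho)=a_{-\de}\rho+a_\de M$. The difference equation \eqref{GDE} therefore gives
\be\label{Kshift}
\cK(\rho;m+ia_\de(M-\rho))=\cK_\de(\rho;m)\prod_{e\in M}\sinh(\ga a_\de m_e+i\pi\rho_e),
\ee
where
\[
\cK_\de(\rho;m)\equiv(-2i)^{|V|/2}\prod_eG(m_e-ia+ia_{-\de}\rho_e)
\]
does not depend on $M$.

The decay of $\cK$ is governed by
\be\label{N}
N_\rho(m)\equiv\sum_e(1/2-\rho_e)|m_e|.
\ee
Let $\mu\equiv M-\rho$ and $0\le s<2a$. In $\cK(\rho;m+is\mu)$ the arguments of $G$ have imaginary parts $-a+(2a-s)\rho_e+sM_e>-a$, so no poles occur. By \eqref{Gb1} we have
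\be\label{Kb}
|\cK(\rho;m+is\mu)|\le C\exp\big(-\ga(2a-s)N_\rho(m)-\ga sN_M(m)\big),\qquad m\in\cZ,
\ee
locally uniformly in $s$. By Lemma~\ref{LN} the right-hand side decays exponentially on $\cZ$.

In particular, \eqref{Q} defines a bounded operator that is norm continuous and exponentially decaying in $h$. (We normalize Lebesgue measure on the fibres so that integration over $h$ gives Lebesgue measure on $\cZ$.) The classes of the elements of $\ker\om$ span $\R^2$, so $\cB$ maps onto $\cZ/\ker\om$. Hence $Q(\rho;h)$ is the Weyl transform of an integrable function on $\cZ/\ker\om$, and is therefore compact. From $\overline{\cK(\rho;m)}=\cK(\rho;-m)$ we get $Q(\rho;h)^*=Q(\rho;-h)$.

A shift of $m$ by $is\mu$ changes $h$. For this reason we work with
\be
Q[\phi]\equiv\int_{\R^2}\phi(h)Q(\rho;h)\,dh,
\ee
where $\phi$ is a linear combination of Gaussians on $\R^2$. The adjoint of $Q[\phi]$ is of the same form.

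\begin{lemma}\label{Lshift}
Let $\mu=M-\rho$, $0\le s<2a$ and $\xi,\xi'\in\cD$. Then $\langle Q[\phi]\xi,W(-is\mu)\xi'\rangle$ and $\langle Q[\phi]W(-is\mu)\xi,\xi'\rangle$ are given by
\be\label{shifted}
\int_\cZ\cK(\rho;m+is\mu)\,\phi([m]+is[\mu])\,e^{\pm\ga s\om(\mu,m)}\langle W(m)\xi,\xi'\rangle\,dm,
\ee
with the upper and the lower sign, respectively. If $s<a$, then $W(-is\mu)Q[\phi]$ is everywhere defined and bounded.
\end{lemma}

\begin{proof}
By \eqref{Weyl}, the two inner products equal
\[
\int_\cZ\cK(\rho;m)\phi([m])e^{\pm\ga s\om(\mu,m)}\langle W(m-is\mu)\xi,\xi'\rangle\,dm.
\]
We shift $m$ to $m+is\mu$. The exponential depends only on $m$ modulo $\ker\om$, so it is absorbed by the Gaussian bound \eqref{Gauss}. Hence \eqref{Kb} justifies the shift, and \eqref{shifted} results.

The exponent in \eqref{Kb} equals $-2a\ga N_\rho(m)+\ga s\sum_e\mu_e|m_e|$. For $m\in\cB$, Lemma~\ref{Lineq} therefore gives
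\[
|\cK(\rho;m+is\mu)|\,e^{\ga s\om(\mu,m)}\le Ce^{-2\ga(a-s)N_\rho(m)}.
\]
For general $m\in\cZ$ the same bound holds with an extra factor $e^{C|[m]|}$, which is absorbed by $\phi$. So for $s<a$ the function multiplying $\langle W(m)\xi,\xi'\rangle$ in \eqref{shifted} is integrable. Since $\cD$ is a core for $W(-is\mu)$ by Lemma~\ref{Lcore}, the last assertion follows.
\end{proof}

\begin{theorem}\label{Tcom}
For $\rho\in\cR$ and $h\in\R^2$, the compact operator $Q(\rho;h)$ commutes with the spectral projections of every $H_{\de,k}$ and of $H$.
\end{theorem}

\begin{proof}
Take $s=a_\de$ in Lemma~\ref{Lshift}, sum over $[M]=k$ and use \eqref{Kshift}. This shows that $\langle Q[\phi]\xi,H_{\de,k}\xi'\rangle$ and $\langle Q[\phi]H_{\de,k}\xi,\xi'\rangle$ are given by
\be\label{HQ}
\int_\cZ\cK_\de(\rho;m)\,\phi([m]+ia_\de\hat k)\,S_k^\pm(\ga a_\de m)\,\langle W(m)\xi,\xi'\rangle\,dm.
\ee
By \eqref{id1} they are equal.

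Let $\mathfrak h$ be the closed form of $H_{\de,k}$. By Lemma~\ref{Lcore}, its domain is the intersection of the domains of the operators $W(-ia_\de(M-\rho)/2)$ with $[M]=k$. Since $a_\de/2<a$, Lemma~\ref{Lshift} shows that $Q[\phi]$ and $Q[\phi]^*$ map $\cH$ boundedly into this domain. We have just seen that
\[
\mathfrak h(Q[\phi]\xi,\xi')=\mathfrak h(\xi,Q[\phi]^*\xi')
\]
on $\cD$, and by continuity this extends to the form domain. Taking $\xi$ in the domain of $H_{\de,k}$, we get $Q[\phi]H_{\de,k}\subset H_{\de,k}Q[\phi]$. Thus $Q[\phi]$ commutes with the spectral projections of $H_{\de,k}$. Summing over $k$, the same argument applies to $H$. Finally, $Q(\rho;h)$ is a norm limit of operators $Q[\phi]$.
\end{proof}

\section{A limit formula for the integral operators}

Let $M_0$ and $M_1$ be the matchings at two adjacent corners. Fix $\rho\in\cR$ and put
\be\label{rhoep}
\rho^0\equiv(M_0+M_1)/2,\qquad\rho^\ep\equiv\rho^0+\ep(\rho-\rho^0)\in\cR,\qquad0<\ep\le1/2.
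\ee
Let $E_0$ and $E_1$ be the sets of edges on which $\rho^0$ equals $0$ and $1$. For $\ep\to0$, the corresponding factors of $\cK(\rho^\ep;0)$ approach a pole and a zero of $G$. Their numbers differ by
\be\label{count}
|E_0|-|E_1|=\sum_e(1-2\rho^0_e)=|E|-|V|=|F|.
\ee

By (G2), the remaining edges form disjoint zigzag cycles $Z_1,\ldots,Z_r$. None of them is null-homologous, by (G1). So they are parallel, and cut the torus into $r$ annuli. Let $C_j\subset E_0$ be the set of edges outside $Z_j$ whose black end lies on $Z_j$. Since $Z_j$ is a zigzag path, these are exactly the edges crossed by a parallel copy of $Z_j$ on one side, and they are all crossed in the same direction. Hence
\be\label{Cj}
C_j\ne\emptyset,\qquad\sum_{e\in C_j}m_e=0,\quad m\in\cB.
\ee

Let $\cB_0$ consist of the cycles $\partial y$ with $y$ constant on each annulus. It has dimension $r-1$ and lies in $\ker\om$. Its orthogonal complement $\cB'$ in $\cB$ has dimension $d\equiv|F|-r$. For $\eta\in\cB'$ we define
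\be\label{R}
\nu\equiv2a(\rho-\rho^0)-i\eta,\qquad R(\eta)\equiv\prod_{e\in E_1}(-\nu_e)\Big/\prod_{e\in E_0}\nu_e.
\ee
On $E_0\cup E_1$ the real part of $\nu_e$ is nonzero, so $|\nu_e|$ is comparable to $1+|\eta_e|$.

\begin{lemma}\label{LR}
The function $R$ is integrable over $\cB'$, and its integral is positive.
\end{lemma}

\begin{proof}
Write $\eta=\partial y$. Then $R$ is a product over the annuli. Each factor depends only on the values of $y$ on that annulus, modulo constants, and these are independent coordinates on $\cB'$. For integrability it therefore suffices to consider one annulus, with $p\ge2$ faces.

Arrange the $p$ values of $y$ in increasing order. Let $x_1\ge\cdots\ge x_{p-1}$ be the gaps between consecutive values, each increased by $1$ and sorted by size, and put $x_p\equiv1$. There are finitely many ways to order the values and the gaps, and for each of them $x_1,\ldots,x_{p-1}$ are affine coordinates. The number $1+|\eta_e|$ is comparable to the largest $x_j$ whose gap separates the two faces of $e$, or to $1$ if there is none. Hence the modulus of our factor is comparable to
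\[
\prod_{j=1}^{p-1}(x_j/x_{j+1})^{-d_j},
\]
where $d_j$ is the sum of $1-2\rho^0_e$ over the edges whose faces are separated by one of the $j$ largest gaps. These gaps divide the faces into $j+1$ sets $S$, and $d_j=\sum_SP_{\rho^0}(S)$ in the notation \eqref{P}. By Lemma~\ref{Lside} we have $d_j\ge j+1$. So the product is at most
\[
x_1^{-1}\prod_{j=1}^{p-1}x_j^{-1}\le\prod_{j=1}^{p-1}x_j^{-1-1/p},
\]
which is integrable over $x_j\ge1$.

We turn to positivity. For $e\in E_1$, the number $-\nu_e$ is the sum of $\nu$ over the other edges at the black end of $e$, and these belong to $E_0$. Expanding the numerator of $R$ gives
\[
R=\sum_T\prod_{e\in T}\nu_e^{-1},
\]
where $T$ is obtained from $E_0$ by removing one edge at each black vertex outside $Z_1,\ldots,Z_r$. Thus $T$ contains the disjoint sets $C_1,\ldots,C_r$, and $|T|=|F|$ by \eqref{count}. On $E_0$ we have $\re\nu_e=2a\rho_e>0$, so we can write $\nu_e^{-1}=\int_0^\infty e^{-s_e\nu_e}ds_e$. For $0<\lambda\le1$ this gives
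\[
\int_{\cB'}e^{-\lambda^2|\eta|^2}\prod_{e\in T}\nu_e^{-1}\,d\eta=\Big(\frac{\sqrt\pi}{\lambda}\Big)^d\int_{[0,\infty)^T}e^{-2a\,s\cdot\rho}\,e^{-|s'|^2/4\lambda^2}\,ds,
\]
with $s'$ the orthogonal projection of $s$ on $\cB'$.

The integrand on the right is positive. Choose one edge in each $C_j$, and restrict the integration to the vectors $s=\sum_jt_j1_{C_j}+v$, where $t_j\in[0,1]$, and $v$ vanishes on the chosen edges and has its other $d$ entries in $[0,\lambda]$. This set has volume $\lambda^d$. On it $s$ is bounded, and $|s'|\le\lambda\sqrt d$ by \eqref{Cj}. So each term has a positive lower bound independent of $\lambda$. Summing over $T$ and letting $\lambda\to0$ completes the proof.
\end{proof}

\begin{theorem}\label{Tlim}
Let $c=0$ in \eqref{Wc}. Then $\ep^{2r-1}Q(\rho^\ep;0)$ converges strongly to a nonzero multiple of the identity as $\ep\to0$.
\end{theorem}

\begin{proof}
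Substitute $m=\tau/\ep+\ep\eta$ in \eqref{Q}, with $\tau\in\cB_0$ and $\eta\in\cB'$. Since $W_0$ is trivial on $\cB_0$, we obtain, up to a constant factor,
\be\label{resc}
\ep^{2r-1}Q(\rho^\ep;0)=\int_{\cB_0}d\tau\int_{\cB'}d\eta\ \ep^{|F|}\cK(\rho^\ep;\tau/\ep+\ep\eta)\,W_0(\ep\eta).
\ee
The operator $W_0(\ep\eta)$ converges strongly to the identity. The argument of the $G$-factor of the edge $e$ is
\[
-ia+i\ep\nu_e\quad(e\in E_0),\qquad ia+i\ep\nu_e\quad(e\in E_1),\qquad\tau_e/\ep+i\ep\nu_e\quad(e\in Z_j).
\]

We first find the pointwise limit. By \eqref{Gpole} and \eqref{count}, the factors from $E_0\cup E_1$, multiplied by $\ep^{|F|}$, converge to $\kappa^{|F|}R(\eta)$. Along $Z_j$ the numbers $\tau_e$ alternate in sign and have a common modulus $|\tau_j|$. We pair the two edges of $Z_j$ at each of its black vertices $b$. By the reflection equation their factors multiply to
\[
G(z)/G(z+i\ep\nu_b),\qquad z=|\tau_j|/\ep+O(\ep),
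\]
where $\nu_b$ is the sum of $\nu$ over the edges of $C_j$ at $b$. This ratio converges to $\exp(-\ga|\tau_j|\nu_b)$, by \eqref{Gas} if $\tau_j\ne0$ and by continuity otherwise. By \eqref{Cj}, the sum of $\nu_b$ along $Z_j$ is the positive number $\beta_j\equiv2a\sum_{e\in C_j}\rho_e$. So the scalar part of the integrand in \eqref{resc} converges to
\be\label{ptlim}
\kappa^{|F|}R(\eta)\exp\Big(-\ga\sum_j\beta_j|\tau_j|\Big).
\ee

To dominate the convergence, we use
\[
N_{\rho^\ep}(m)=(1-\ep)\ep N_{\rho^0}(\eta)+\ep N_\rho(m)\ge C_1(\ep|\eta|+|\tau|),\qquad C_1>0,
\]
which follows from Lemmas~\ref{LN} and~\ref{Lside}. Then \eqref{Gb2} gives
\[
\ep^{|F|}|\cK(\rho^\ep;m)|\le C|R(\eta)|(1+\ep|\eta|)^{|E_0|}e^{-2a\ga C_1(\ep|\eta|+|\tau|)}\le C'|R(\eta)|e^{-2a\ga C_1|\tau|},
\]
with constants independent of $\ep$. By Lemma~\ref{LR} this bound is integrable and the integral of \eqref{ptlim} is nonzero. The theorem follows by dominated convergence.
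\end{proof}

\section{An application to the spectral problem for the Hamiltonians}

We need two more facts, both valid for every $c$.

\begin{lemma}\label{Lcomp}
The operator $H$ has compact resolvent.
\end{lemma}

\begin{proof}
Since the graph is bipartite, the nonnegative vectors with sum $1$ at each vertex form the convex hull of the matchings. Any $\rho\in\cR$ has positive entries, so the convex hull of the cycles $M-\rho$ is a neighbourhood of $0$ in $\cZ$. For nonzero $\xi\in\cD$, the function $m\mapsto\log\langle W(-im)\xi,\xi\rangle$ is convex on $\cZ$, by \eqref{Weyl} and the Cauchy-Schwarz inequality. Hence
\[
\langle W(-ia_+m)\xi,\xi\rangle\le\langle H\xi,\xi\rangle
\]
for all small $m\in\cZ$. It follows that a multiple of $H$ dominates $\sum_j(\cosh\ep x_j+\cosh\ep p_j)$ for some $\ep>0$, where $x_j,p_j$ are the position and momentum operators. So a multiple of $H$ dominates the harmonic oscillator, whose form domain is compactly embedded in $\cH$.
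\end{proof}

\begin{lemma}\label{Lran}
For $\rho\in\cR$, the closure of the range of $Q(\rho;0)$ is spanned by joint eigenvectors of the operators $H_{\de,k}$.
\end{lemma}

\begin{proof}
The operator $Q(\rho;0)$ is compact and self-adjoint. Let $\cV$ be its eigenspace for a nonzero eigenvalue. By Theorem~\ref{Tcom} it reduces every Hamiltonian. Being finite-dimensional, it lies in all their domains and is invariant under all of them. For two Hamiltonians $A,B$ and $\psi\in\cV$, $\xi\in\cD$, we get from \eqref{alg}
\[
\langle AB\psi,\xi\rangle=\langle\psi,BA\xi\rangle=\langle\psi,AB\xi\rangle=\langle BA\psi,\xi\rangle.
\]
So the Hamiltonians restrict to commuting Hermitian matrices on $\cV$.
\end{proof}

Now fix $c$, and consider the representations \eqref{Wc} with linear forms $uc$, $u\in\R$. We write $H_{\de,k}(u)$, $H(u)$ and $Q_u(\rho;h)$ for the corresponding operators. By \eqref{Kb}, $Q_u(\rho;h)$ is real-analytic in $u$ in the operator norm. The terms of \eqref{Ham} depend on $u$ only through the coefficients $e^{ua_\de c(M-M_*)}$. So the form domains do not depend on $u$, and $H_{\de,k}(u)$ and $H(u)$ are self-adjoint analytic families of type (B). In particular, their resolvents are real-analytic in $u$.

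We invoke the theorem of Rellich and Kato \cite[Chapter~VII, Theorem~3.9 and Remark~4.22]{Kat76}: a self-adjoint analytic family of type (B) with compact resolvent has eigenvalues and orthonormal eigenvectors that are real-analytic on $\R$, the eigenvectors forming a basis for each $u$. We apply it to $H(u)$, and group together the eigenvectors whose eigenvalues coincide as functions of $u$. This gives
\be\label{dec}
\cH=\bigoplus_j\cV_j(u),
\ee
where each $\cV_j(u)$ has a finite real-analytic orthonormal basis. For $u$ outside a countable set, the spaces $\cV_j(u)$ are exactly the eigenspaces of $H(u)$. For these $u$ they are invariant under all $Q_u(\rho;0)$, by Theorem~\ref{Tcom}.

Fix $j$. By Theorem~\ref{Tlim} there is an $\ep>0$ such that the compression of $Q_0(\rho^\ep;0)$ to $\cV_j(0)$ is invertible. The determinant of the compression of $Q_u(\rho^\ep;0)$ to $\cV_j(u)$ is real-analytic in $u$, so it has at most countably many zeros. Thus for $u$ outside a countable set, every $\cV_j(u)$ lies in the range of some $Q_u(\rho^\ep;0)$. By Lemma~\ref{Lran} the joint eigenvectors then span $\cH$, so the resolvents of the operators $H_{\de,k}(u)$ commute. By continuity they commute for all $u$, in particular for $u=1$.

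Finally, by Lemma~\ref{Lcore} the operator $H$ is the form sum of the commuting positive operators $H_{+,k}$. So it equals their sum in the joint functional calculus. Its eigenspaces therefore reduce all Hamiltonians, and by Lemma~\ref{Lcomp} they are finite-dimensional and span $\cH$. Since the roles of $a_+$ and $a_-$ can be interchanged, we have proved our main result.

\begin{theorem}\label{Tmain}
For every minimal graph, all $a_+,a_->0$ and every $c$, the space $\cH$ has an orthonormal basis $(\psi_n)$ such that
\be
H_{\de,k}\psi_n=E_{\de,k}^{(n)}\psi_n\qquad\text{for }\de=+,-\text{ and all }k.
\ee
For $\de=+,-$ and every $\Lambda>0$, only finitely many $n$ satisfy $\sum_kE^{(n)}_{\de,k}\le\Lambda$.
\end{theorem}

\section{Baxter equations for the joint eigenvalues}

We have not yet used the identity \eqref{id2}. It controls the dependence of $Q(\rho;h)$ on $h$. Let $U(h)$, $h\in\R^2$, be the Schr\"odinger representation on $L^2(\R)$ of
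\be
U(h)U(h')=e^{i\ga\iota(h,h')}U(h+h'),
\ee
and let $\cD_1\subset L^2(\R)$ be the span of the Gaussians. Given $\rho\in\cR$ and a joint eigenvalue $(E_{\de,k})$, define on $\cD_1$
\be\label{curve}
O_\de\equiv\sum_k\vartheta_kE_{\de,k}\,U(-ia_\de\hat k),\qquad\de=+,-.
\ee
Here $U(-ia_+\hat k)=\exp(\hat k_1x+\hat k_2p)$ for a canonical pair with Planck constant $\hbar$. So $O_+$ is the quantized spectral curve with the Kasteleyn phases \eqref{phase}, and $O_-$ is its modular dual.

\begin{theorem}\label{TBax}
For every $\rho\in\cR$ and every joint eigenvalue $(E_{\de,k})$ in Theorem~\ref{Tmain}, there is a nonzero $\Psi\in L^2(\R)$ such that
\be\label{Bax}
O_+^*\Psi=0,\qquad O_-^*\Psi=0.
\ee
\end{theorem}

\begin{proof}
For a normalized joint eigenvector $\psi$, put
\[
q(h)\equiv\langle Q(\rho;h)\psi,\psi\rangle,\qquad\hat q\equiv\int_{\R^2}q(h)U(h)\,dh.
\]
The operator $\hat q$ is bounded, and it vanishes only if $q$ does. We first show that
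\be\label{qO}
\hat q\,O_\de=0\quad\text{on }\cD_1.
\ee
Fix $\zeta,\zeta'\in\cD_1$, and set $\phi(h)\equiv\langle U(h)\zeta,\zeta'\rangle$ and $\phi_k(h)\equiv\langle U(h)U(-ia_\de\hat k)\zeta,\zeta'\rangle$. These are linear combinations of Gaussians, and
\[
\phi_k(h+ia_\de\hat k)=e^{-\ga a_\de\iota(\hat k,h)}\phi(h).
\]
Hence \eqref{HQ} and \eqref{id2} give $\sum_k\vartheta_kQ[\phi_k]H_{\de,k}\xi=0$ for $\xi\in\cD$. Taking the inner product with $\psi$ and using Theorem~\ref{Tcom}, we get
\[
\sum_k\vartheta_kE_{\de,k}\langle Q[\phi_k]\xi,\psi\rangle=0.
\]
By continuity we may take $\xi=\psi$. The sum then equals $\langle\hat qO_\de\zeta,\zeta'\rangle$, which proves \eqref{qO}.

Since $q$ might vanish for the given $c$, we return to the family of Section~4. The spaces $\cV_j(u)$ in \eqref{dec} reduce all Hamiltonians for $u$ outside a countable set, and hence for all $u$ by continuity. On $\cV_j(u)$ their resolvents are commuting real-analytic families of Hermitian matrices. Applying Rellich's theorem to one family after the other, we obtain a real-analytic basis of joint eigenvectors. So the given joint eigenvalue belongs to $\psi(1)$ for a real-analytic normalized joint eigenvector $\psi(u)$. The corresponding operator $\hat q(u)$ is real-analytic in norm, and the coefficients of $O_\de(u)$ are continuous.

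We claim that $\hat q(0)\ne0$. Put $\mu\equiv\rho^0-\rho\in\ker\om$, with $\rho^0$ as in \eqref{rhoep}. The function
\[
s\mapsto\int_\cB\cK(\rho;m+s\mu)\langle W_0(m)\psi(0),\psi(0)\rangle\,dm
\]
is analytic near the strip $0\le\im s<2a$, because $\rho+(\im s/2a)\mu\in\cR$ there. At $s=2ia(1-\ep)$ it equals $\langle Q_0(\rho^\ep;0)\psi(0),\psi(0)\rangle$, which is nonzero for small $\ep$ by Theorem~\ref{Tlim}. So it does not vanish for all real $s$. For real $s$ it equals $q(s[\mu])$ at $u=0$, and the claim follows.

Let $A$ be the first nonzero Taylor coefficient of $\hat q(u)$ at $u=1$. Dividing \eqref{qO} by the corresponding power of $u-1$ and letting $u\to1$, we obtain $AO_\de=0$ on $\cD_1$ for $\de=+,-$. Any nonzero $\Psi$ in the range of $A^*$ now satisfies \eqref{Bax}.
\end{proof}

\appendix

\section{The hyperbolic gamma function}

We use the function $G(z)=G(a_+,a_-;z)$ of \cite{R97}. The following facts are also listed in \cite[Appendix~A]{HR18}. It is meromorphic, and satisfies
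\be\label{GDE}
G(z+ia_\de/2)=2\cosh(\pi z/a_{-\de})\,G(z-ia_\de/2),\qquad\de=+,-,
\ee
as well as the reflection equation $G(z)G(-z)=1$ and $\overline{G(z)}=G(-\bar z)$. It has no poles for $\im z>-a$. In the strip $|\im z|\le a$ its only pole is $-ia$ and its only zero is $ia$, and both are simple. So there is a constant $\kappa\ne0$ with
\be\label{Gpole}
G(-ia+iv)\sim\kappa/v,\qquad G(ia+iv)\sim-v/\kappa,\qquad v\to0.
\ee
For a real constant $\chi_0$ we have
\be\label{Gas}
G(z)=\exp\big(\mp i(\chi_0+\ga z^2/2)\big)(1+o(1)),\qquad\re z\to\pm\infty,
\ee
uniformly for $\im z$ in compact sets.

Two bounds follow at once. For $y$ in a compact subset of $(-a,\infty)$,
\be\label{Gb1}
|G(x+iy)|\le Ce^{\ga y|x|},\qquad x\in\R,
\ee
and on the closed strip $|y|\le a$,
\be\label{Gb2}
|G(z)|\le C\,\frac{|z-ia|}{|z+ia|}\,e^{\ga y|x|},\qquad z=x+iy.
\ee

\section{Bounds for fractional matchings}

A fractional matching is a nonnegative $\rho\in\R^E$ with sum $1$ at each vertex. Some coefficients of the function $N_\rho$ in \eqref{N} may be negative, so its positivity needs a proof.

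\begin{lemma}\label{LN}
Let $\rho$ be a fractional matching and $m\in\cZ$. Then $N_\rho(m)\ge0$. If $N_\rho(m)=0$ and all $m_e\in\{0,\pm1\}$, then the support of $m$ consists of disjoint simple cycles, and $\rho$ vanishes on all other edges that meet them. If $\rho\in\cR$, then $N_\rho(m)\ge C|m|$ on $\cZ$ for some $C>0$.
\end{lemma}

\begin{proof}
We have
\[
2N_\rho(m)=\sum_v\Big(\frac12\sum_{e\ni v}|m_e|-\sum_{e\ni v}\rho_e|m_e|\Big).
\]
The entries of $m$ at $v$ sum to zero, so each $|m_e|$ is at most $\frac12\sum_{e'\ni v}|m_{e'}|$. Hence every bracket is nonnegative. It vanishes only if this maximum is attained on every edge at $v$ with $\rho_e>0$. This gives the second assertion.

If all $\rho_e$ are positive and $N_\rho(m)=0$, then every vertex on the support of $m$ is bivalent. The graph is connected and is not a cycle, so $m=0$. The last assertion follows by homogeneity.
\end{proof}

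For a set $S$ of faces we put
\be\label{P}
P_\rho(S)\equiv N_\rho(\partial1_S).
\ee
Writing $S_x\equiv\{f\mid y_f>x\}$, we have
\be\label{coarea}
N_\rho(\partial y)=\int_\R P_\rho(S_x)\,dx.
\ee
Let $I(S)$ be the set of edges with both sides in $S$. If $\rho$ is a convex combination of corner matchings, then summing \eqref{face} over $S$ gives
\be\label{Pint}
P_\rho(S)=|S|-\sum_{e\in I(S)}(1-2\rho_e).
\ee

\begin{lemma}\label{Lineq}
Let $\rho\in\cR$, let $M$ be a matching and put $\mu=M-\rho$. Then
\be
\sum_e\mu_e|m_e|+|\om(\mu,m)|\le2N_\rho(m),\qquad m\in\cB.
\ee
\end{lemma}

\begin{proof}
Let $E(S)$ and $V(S)$ be the sets of edges and vertices of the faces in $S$. For $m=\partial y$, formula \eqref{omex} and $\sum_e\mu_e=0$ give
\[
\sum_e\mu_e|m_e|-\om(\mu,m)=2\sum_e\mu_e\max(y_{f(e)},y_{f'(e)})=2\int_\R\ \sum_{e\in E(S_x)}\mu_e\,dx.
\]
Replacing $y$ by $-y$ changes the sign of $\om(\mu,m)$. By \eqref{coarea} it is therefore enough to prove
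\be\label{goal}
\sum_{e\in E(S)}\mu_e\le P_\rho(S),\qquad\emptyset\ne S\ne F.
\ee

The matching $M$ has at most $|V(S)|/2$ edges in $E(S)$. Also, \eqref{P} and \eqref{Pint} yield $\sum_{e\in E(S)}(1-2\rho_e)=|S|+P_\rho(S)$. Hence
\be\label{Euler}
2\sum_{e\in E(S)}\mu_e\le|V(S)|-|E(S)|+|S|+P_\rho(S).
\ee
The first three terms form the Euler characteristic of the union of the closed faces in $S$. This is a proper subcomplex of the torus, so its Euler characteristic is at most the number of its components with vanishing first homology.

The function $P_\rho$ is additive over the components and nonnegative. So \eqref{goal} follows from \eqref{Euler} if $P_\rho(S')\ge1$ for each component $S'$ with vanishing first homology. Since $P_\rho$ is affine in $\rho$, we may check this for a corner matching $M'$. By \eqref{Pint}, $P_{M'}(S')$ is an integer. If it were zero, Lemma~\ref{LN} would give a cycle in this component along which $M'$ alternates. This cycle is null-homologous, and switching $M'$ along it contradicts (G1).
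\end{proof}

The last lemma uses the notation of Section~3.

\begin{lemma}\label{Lside}
If $S$ is a nonempty proper subset of the faces of one annulus, then $P_{\rho^0}(S)\ge1$. Moreover, $N_{\rho^0}(\eta)\ge C|\eta|$ on $\cB'$ for some $C>0$.
\end{lemma}

\begin{proof}
By \eqref{Pint} and Lemma~\ref{LN}, $P_{\rho^0}(S)$ is a nonnegative integer. Suppose it is zero. Then the support of $\partial1_S$ consists of cycles along which both $M_0$ and $M_1$ alternate. Such a cycle either equals some $Z_j$ or is disjoint from all of them. Since the annulus is connected, the second case occurs.

Switching along that cycle changes $[M_0]$ and $[M_1]$ by the same vector. This vector is nonzero by (G1). It is parallel to $[M_1]-[M_0]$, because the cycle does not meet the $Z_j$. So one of the two new matchings has its class outside the Newton polygon, which is absurd.

The edges of the $Z_j$ do not contribute to $N_{\rho^0}$. We can therefore apply \eqref{coarea} to each annulus separately. This shows that $N_{\rho^0}(\partial y)$ is at least the sum of the oscillations of $y$ on the annuli, and this sum is a norm on $\cB'$.
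\end{proof}

\section{Weyl operators on Gaussian functions}

A Gaussian is the exponential of a complex quadratic polynomial whose quadratic part has negative definite real part. For complex $m$, the operator $W(m)$ is a complex translation times an exponential. It preserves $\cD$, and \eqref{Weyl} remains valid there. For $\xi,\xi'\in\cD$, Gaussian integration shows that $\langle W(m)\xi,\xi'\rangle$ is entire in $m$, and that
\be\label{Gauss}
|\langle W(m)\xi,\xi'\rangle|\le C\exp\big(-C'\,{\rm dist}(\re m,\ker\om)^2\big),\qquad C'>0,
\ee
uniformly for $\im m$ in compact sets.

\begin{lemma}\label{Lcore}
Let $A_j=W(-i\mu_j)$ with $\mu_1,\ldots,\mu_p\in\cZ$. Then $\cD$ is dense in the intersection of the domains of the $A_j$, with respect to the sum of the graph norms. In particular, this intersection is the form domain of the Friedrichs extension of $\sum_jA_j^2$ from $\cD$.
\end{lemma}

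\begin{proof}
Let $p_\ep$ be the centred Gaussian probability density on $\cZ$ with variance $\ep$, and put $R_\ep\equiv\int p_\ep(m)W(m)\,dm$. We have
\[
A_jW(m)=e^{2\ga\om(\mu_j,m)}W(m)A_j.
\]
So for $\psi$ in the intersection, $R_\ep\psi\to\psi$ in all graph norms as $\ep\to0$.

The operator $R_\ep$ preserves $\cD$, and on $\cD$ a contour shift gives
\[
A_jR_\ep=\int p_\ep(m+i\mu_j)e^{\ga\om(\mu_j,m)}W(m)\,dm.
\]
Hence $A_jR_\ep$ is bounded. If $\xi_n\in\cD$ converges to $\psi$ in $\cH$, then $R_\ep\xi_n\in\cD$ converges to $R_\ep\psi$ in all graph norms.
\end{proof}

\end{document}
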